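\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[On annihilation with drift and exclusion]{On the decay exponent $1/3$ for two-species annihilation with drift and exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density of the reaction $A+B\to\emptyset$ on $\Z$, with exclusion between like particles, a common drift $\gamma>0$ and independent initial occupations with equal densities $\varrho_0$, is asymptotic to $c_*(2\varrho_0/(\gamma\tau))^{1/3}$ as the time $\tau$ tends to $\infty$. This confirms the law proposed in 1995 by Janowsky and by Ispolatov, Krapivsky and Redner. The two species may have different diffusivities, and $c_*$ is an absolute constant. We also show that the species segregate and that the rescaled height function converges to the viscosity solution of $D_tv=D_xv|D_xv|$ with a Brownian initial datum.
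\end{abstract}
\maketitle

\section{Introduction}

The object of this paper is a particle system on $\Z$ in which every site is empty or holds one particle, of type $A$ or $B$. We set $\xi(\tau,z)=0,1,-1$, respectively, in the three cases. The pair $(\xi(\tau,z),\xi(\tau,z+1))$ makes the transitions
\begin{equation}\label{model}
(\pm1,0)\xrightarrow{\;p_\pm\;}(0,\pm1),\qquad
(0,\pm1)\xrightarrow{\;q_\pm\;}(\pm1,0),\qquad
(\pm1,\mp1)\xrightarrow{\;p_\pm+q_\mp\;}(0,0).
\end{equation}
Thus, each species performs an asymmetric exclusion process, and unlike particles annihilate on contact. We assume that the drifts $p_\pm-q_\pm$ have a common value $\gamma>0$. For independent initial occupations, with density $\varrho_0$ for each species, we prove that the density of each species satisfies
\begin{equation}\label{law}
\varrho(\tau)\sim c_*\Big(\frac{2\varrho_0}{\gamma\tau}\Big)^{1/3},\qquad \tau\to\infty .
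\end{equation}
The constant $c_*\in(0,\infty)$ and the spatial structure of the system are described by the Cauchy problem
\begin{equation}\label{HJ}
\left\{
\begin{array}{ll}
D_tv=H(D_xv), & t>0,\ x\in\R,\\[1mm]
v(0,x)=f(x), & x\in\R,
\end{array}\right.
\qquad H(a):=a|a|,
\end{equation}
with $f$ a two-sided Brownian motion.

The reaction $A+B\to\emptyset$ has mostly been studied without exclusion. For simple random walks with equal rates, Bramson and Lebowitz \cite{BL91} proved that the density on $\Z^d$ has order $\tau^{-d/4}$ when $d\le4$, and in \cite{BL01} they obtained a Gaussian scaling limit for $d<4$. Lower bounds for unequal rates are proved in \cite{CRS,JJLS}, and the parking process, where one species does not move, is treated in \cite{BP}. The symmetric model with exclusion is considered in \cite{Be}.

One might expect a common drift to disappear in a moving frame. However, Janowsky \cite{Ja} found in simulations that, in the presence of exclusion, it changes the one-dimensional exponent from $1/4$ to $1/3$. Ispolatov, Krapivsky and Redner \cite{IKR} explained this value heuristically, by describing each single-species domain with the Burgers equation. The role of exclusion has recently been reconsidered in \cite{PT}. We know of no earlier proof of either the upper or the lower bound contained in \eqref{law}.

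The closest rigorous theory is that of hydrodynamic limits for attractive systems \cite{Re,BGRS}, which allows nonconvex fluxes. It concerns densities of order one, and it does not give a rate of decay. In the regime of \eqref{law} the density vanishes, the speed of the moving frame is much larger than the characteristic speeds in that frame, and the initial datum in \eqref{HJ} has unbounded variation. Moreover, the number of particles is the total variation of the height function, which does not pass to the limit under uniform convergence.

Our comparison argument parallels an idea of Addona and Lorenzi \cite{AL}. For weakly coupled parabolic systems whose diffusion terms change from one equation to another, they dominate each component of a sign-changing solution by means of an auxiliary order-preserving system with the same principal parts. This leads them to sup-norm bounds and then to gradient bounds of order $t^{-1/2}$. Following them, we allow the components to have different diffusivities. Here, the auxiliary system is the pair of exclusion processes obtained by switching off the reaction, each with its own rates. Its stationary solutions dominate the nonlinear part of the current, which has no sign. From this we obtain a sup-norm bound for the height and then a gradient bound, in the strong form of a sitewise domination of $\xi$ by stationary configurations of density of order $\tau^{-1/3}$.

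Several tools come from earlier work. For particles, the comparison principle is the classical basic coupling \cite{Li}. The marks in Section \ref{sec3} adapt the use of blocking measures for second class particles in \cite{FKS} and the microscopic concavity argument in \cite{BS}. The identification of the limit follows the pattern of \cite{BaSo}, and the computation in the appendix is a low-density form of the second-order Boltzmann--Gibbs principle of \cite{GJ}.

Let us describe the content of the sections. Section \ref{sec2} contains the hypotheses, the comparison principle and a family of barriers. The uniform estimates are proved in Section \ref{sec3}. In Section \ref{sec4} we deal with deterministic initial data: we prove convergence to the solution of \eqref{HJ} and segregation of the species. Formula \eqref{law} is proved in Section \ref{sec5}, and two examples are given in Section \ref{sec6}.

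\medskip
\paragraph{\bf Notation}
We write $a^\pm=\max\{\pm a,0\}$. Microscopic variables are denoted by $(\tau,z)$. Given $n\in\N$, the \emph{rescaled coordinates} of $(\tau,z)$ are $(t,x)=(n^{-3}\tau,n^{-2}(z-\tau))$, and the rescaled version of a function $h(\tau,z)$ is
\[
h^n(t,x)=n^{-1}h\big(n^3t,\lfloor n^3t+n^2x\rfloor\big).
\]
The letter $C$ denotes positive constants which may depend on the rates and on the parameters declared fixed, but never on $n$.

\section{Hypotheses and comparison results}\label{sec2}

\begin{hyp}\label{hyp}
\begin{enumerate}[\rm (i)]
\item $p_+>q_+\ge0$ and $p_->q_-\ge0$;
\item $p_+-q_+=p_--q_-=:\gamma$.
\end{enumerate}
\end{hyp}

These conditions are always in force. By a change of the time unit, we take $\gamma=1$ in all the proofs and whenever rescaled coordinates are used.

We attach to every bond $\{z,z+1\}$ four independent Poisson clocks, with rates $p_+,q_+,p_-,q_-$. Each ring specifies a species, a \emph{departure} site and an \emph{arrival} site. If the departure site holds a particle of that species and the arrival site does not, then the particle jumps, and it annihilates if it lands on an unlike particle. Almost surely, no two rings are simultaneous and, in every bounded time interval, there are infinitely many silent bonds in both directions. Hence, the clocks determine the evolution of every configuration from every starting time. We call such an evolution a \emph{solution}. All the solutions use the same clocks.

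A \emph{height} of a solution $\xi$ is a real function $h$ such that $h(\tau,z)-h(\tau,z-1)=\xi(\tau,z)$ and $h(\cdot,z)$ changes only at rings of $\{z,z+1\}$. It is unique up to an additive constant. For solutions starting at time $0$ we take $h(0,0)=0$.

Changing the signs of $\xi$ and $h$ exchanges the species. Since Hypotheses \ref{hyp} are symmetric and $H$ is odd, each statement below has a \emph{mirror version}, which we use freely. We denote by $G_\pm(\tau,\tau_0)$ the exclusion evolutions on $\{0,1\}^\Z$ driven by the clocks of the two species.

\begin{prop}\label{comp}
Let $\xi,\tilde\xi$ be solutions with heights $h,\tilde h$, and let $\tau\ge\tau_0$.
\begin{enumerate}[\rm (i)]
\item If $\xi\le\tilde\xi$ at time $\tau_0$, then the same holds at time $\tau$. In particular,
\[
\xi^\pm(\tau,\cdot)\le G_\pm(\tau,\tau_0)\xi^\pm(\tau_0,\cdot).
\]
\item If $h\le\tilde h$ at $z-1,z,z+1$ just before a ring of $\{z,z+1\}$, then the same holds after the ring. In particular, the order between heights is preserved.
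\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $a,b$ be the values at the departure and arrival sites of an $A$-ring. They become $a-J$ and $b+J$, where $J=1_{\{a=1,\,b\le0\}}$. Both expressions are nondecreasing in $a$ and in $b$. The $B$-rings are symmetric. The last assertion follows from $-\xi^-\le\xi\le\xi^+$.

(ii) An $A$-ring to the right or to the left replaces $h(z)$, respectively, by
\[
\min\big\{h(z),\max\{h(z-1),h(z+1)-1\}\big\},\quad
\max\big\{h(z),\min\{h(z+1),h(z-1)+1\}\big\}.
\]
These expressions and their mirror versions are nondecreasing in $h$.
\end{proof}

Let $(U_z)_{z\in\Z}$ be independent uniform variables on $(0,1)$, independent of the clocks. For $|k|\le n$ we denote by $\eta_k$ the solution with
\[
\eta_k(0,z)={\rm sgn}(k)1_{\{U_z\le|k|/n\}},
\]
and by $g_k$ its height. Then $\eta_k$ is nondecreasing in $k$, and $|\eta_k|$ is a stationary exclusion process, whose law at each time is the Bernoulli product measure of density $|k|/n$ (see \cite[Chapter VIII]{Li}).

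In the moving frame, the relevant part of the current is
\[
\beta_\xi(\tau,z)=\xi^+(\tau,z)\xi^+(\tau,z+1)-\xi^-(\tau,z)\xi^-(\tau,z+1).
\]
For $0\le\phi\in C^1_c(\R)$ with integral one, we set $\phi_\tau(z)=\int_z^{z+1}\phi(n^{-2}(y-\tau))dy$ and
\[
I_\xi(s,t)=n^{-3}\int_{n^3s}^{n^3t}\sum_z\phi_\tau(z)\beta_\xi(\tau,z)\,d\tau .
\]
Note that $I_\xi$ is nondecreasing in $\xi$.

\begin{lemm}\label{flux}
Fix $T\ge1$ and $\phi$ as above. Let $1\le K\le n$ and $s\in[0,T]$. Let $\xi$ be a solution which starts at time $n^3s$ from a configuration that lies between $\eta_{-K}$ and $\eta_K$ and is independent of the later rings. Then
\[
\int_\R\phi(x)\big(h^n(t,x)-h^n(s,x)\big)dx=I_\xi(s,t)+R(t),\qquad
\E\sup_{s\le t\le T}R(t)^2\le CK^2n^{-2}.
\]
\end{lemm}

\begin{proof}
We have $\int\phi\,h^n(t,\cdot)\,dx=n^{-3}\sum_z\phi_\tau(z)h(\tau,z)$, where $\tau=n^3t$. Since $\gamma=1$, the drift of $h(\cdot,z)$ is
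\[
-p_+\xi^+(z)+q_+\xi^+(z+1)+p_-\xi^-(z)-q_-\xi^-(z+1)+\beta_\xi(z).
\]
Summing by parts gives $\sum_zh(z)D_\tau\phi_\tau(z)=\sum_z\phi(n^{-2}(z-\tau))\xi(z)$. Hence, $n^3R$ is the sum of a martingale and of the time integral of a linear combination of the variables $\pm\xi^\pm(z)$, with coefficients
\[
\phi(n^{-2}(z-\tau))-p_\pm\phi_\tau(z)+q_\pm\phi_\tau(z-1)=O(n^{-2}).
\]
Only $O(n^2)$ of these coefficients are nonzero, and $\xi^\pm\le|\eta_{\pm K}|$ by Proposition \ref{comp}. So the time integral of the absolute value of this combination has $L^2$-norm at most $CKn^2$. The martingale has bounded jumps, which occur only on occupied bonds. Its expected quadratic variation is therefore at most $Cn^3\cdot n^2\cdot K/n$, and Doob's inequality completes the proof.
\end{proof}

We can now construct the barriers. Given $k_1\le k_2$, $s\ge0$ and $x_0\in\R$, we set $z_0=\lfloor n^3s+n^2x_0\rfloor$ and $\Lambda(x)=\max\{k_1x,k_2x\}$. We denote by $b$ the height which starts at time $n^3s$ from
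\[
b(n^3s,z)=\max_{i=1,2}\big(g_{k_i}(n^3s,z)-g_{k_i}(n^3s,z_0)\big).
\]
The corresponding solution initially equals $\eta_{k_1}$ for $z\le z_0$ and $\eta_{k_2}$ for $z>z_0$. Thus, it lies between $\eta_{k_1}$ and $\eta_{k_2}$ at all later times.

\begin{prop}\label{barrier}
Fix $T\ge1$, $\delta\in(0,1]$, $s\in[0,T]$ and $x_0\in\R$. Let $1\le K\le n^{1/25}$ and $|k|,|k_1|,|k_2|\le K$. With probability at least $1-Cn^{-5/4}$,
\begin{equation}\label{plane}
|g_k^n(t,x)-kx-H(k)t|\le\delta(1+|x|),\qquad (t,x)\in[0,T]\times\R,
\end{equation}
and, for every $(t,x)\in[s,T]\times\R$,
\begin{align}
b^n(t,x)&\ge\Lambda(x-x_0)+H(k_1)(t-s)-\delta(1+|x|),\label{low}\\
b^n(t,x)&\le\Lambda(x-x_0)+H(k_2)(t-s)+\delta(K+|x|).\label{up}
\end{align}
\end{prop}

\begin{proof}
It suffices to prove the estimates with $\delta$ multiplied by a constant which depends only on $x_0$. The symbol $O(\cdot)$ refers to such constants.

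{\em Step 1.} At an integer time $\tau$, the variable $|g_k(\tau,z)-g_k(\tau,\tau)|$ is binomial, with mean at most $Kn|x|$. By Bernstein's inequality, it deviates from its mean by more than $\delta n(1+|x|)$ with probability at most $2\exp(-n(1+|x|)/(CK))$. In a unit time interval, $g_k(\cdot,z)$ changes by at most the number of rings of $\{z,z+1\}$, which is a Poisson variable of fixed mean. A union bound shows that, outside an event of probability at most $Cn^{-2}$,
\[
g_k^n(t,x)-g_k^n(t,0)-kx=O(\delta(1+|x|)),\qquad (t,x)\in[0,T]\times\R.
\]
Take $\phi$ supported in $[-1,1]$. By Lemma \ref{flux} and Proposition \ref{BG}, outside a further event of probability at most $CK^6n^{-3/2}\le Cn^{-5/4}$, we have $\int\phi\,(g_k^n(t,\cdot)-g^n_k(0,\cdot))dx=H(k)t+O(\delta)$ on $[0,T]$. Since $g_k^n(0,0)=0$, estimate \eqref{plane} follows.

{\em Step 2.} Assume \eqref{plane} for $k_1$ and $k_2$. Proposition \ref{comp}(ii) gives $b\ge g_{k_i}-g_{k_i}(n^3s,z_0)$ for $i=1,2$, and \eqref{low} follows because $H$ is increasing. Since the increments of $b$ lie between $\eta_{k_1}$ and $\eta_{k_2}$, we also have
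\begin{equation}\label{slope}
b^n(t,x)-b^n(t,y)\le\Lambda(x-y)+\delta(2+|x|+|y|).
\end{equation}
Now take $\phi$ supported in $[x_0-\delta,x_0+\delta]$. We apply Lemma \ref{flux} to $b$ and to $g_{k_2}$, and use the monotonicity of $I_\xi$. Outside an event of probability at most $CK^2n^{-2}$, we get
\[
\int_\R\phi\,\big(b^n(t,\cdot)-b^n(s,\cdot)\big)dx\le H(k_2)(t-s)+O(\delta),\qquad t\in[s,T].
\]
By \eqref{slope} and the equality $b^n(s,x_0)=0$, the left-hand side is $b^n(t,x_0)+O(K\delta)$. Estimate \eqref{up} follows from \eqref{slope} with $y=x_0$.
\end{proof}

\section{Uniform estimates of the height and of its gradient}\label{sec3}

Proposition \ref{comp} propagates a domination which holds at the initial time. Here, we show that the dynamics also creates one.

Let $\xi$ and $\eta\ge0$ be solutions, with integer heights $h$ and $g$. An \emph{excess particle} of the pair $(\xi,\eta)$ is a site $z$ where $\xi=1$ and $\eta=0$. Its \emph{level} is $(h-g)(z)$. Let us list the effects of a ring of $\{z,z+1\}$.
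\begin{enumerate}[\rm (a)]
\item Suppose that $\xi$ has a $B$ on the bond. If the bond carries an excess particle after the ring, then the ring has changed neither $\xi$ nor $\eta$.
\item Otherwise, only $A$-rings act. Let $N_\xi,N_\eta$ be the numbers of particles on the bond. In each configuration, a lone particle ends up on the arrival site. If $N_\xi\le N_\eta$, no excess particle is left on the bond. If $N_\xi=N_\eta+1$, there is exactly one before and after the ring, and its level is the unchanged number $(h-g)(z+1)$. If $N_\xi=N_\eta+2$, nothing changes, and we call the ring \emph{idle}.
\end{enumerate}
Hence, excess particles are never created. They move by nearest-neighbour steps and keep their levels until they disappear. In particular, taking $\eta=0$, we see that $h$ is constant along the trajectory of an $A$. By symmetry, it is constant along the trajectory of a $B$.

A \emph{backward path} from a site with rescaled coordinates $(t,x)$ is a lattice path on the time interval $[0,n^3t]$, with finitely many nearest-neighbour jumps, which ends at that site. For a point of the path with rescaled coordinates $(s,y)$, we write
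\[
\Delta F=F(s,y)-F(t,x),\qquad w=2+|x|+|y|.
\]

\begin{prop}\label{paths}
Fix $T\ge1$ and $\delta\in(0,1]$. Let $\xi$ have a deterministic initial datum and let $0\le k'\le k\le n$. With probability at least $1-Cn^{-2}$, where $C$ does not depend on the datum or on $k,k'$, the following properties hold for $t\le T$.
\begin{enumerate}[\rm (i)]
\item From every site where $\xi>\eta_k$ there is a backward path along which
\begin{equation}\label{two}
\Delta g^n_{k'}-\delta w\le\Delta h^n\le\Delta g^n_k+\delta w .
\end{equation}
\item From every site where $\xi=1$ there is a backward path along which $\xi=1$, and such that $\Delta g_k^n\le\delta w$ at each of its points where $\eta_k=1$.
\end{enumerate}
\end{prop}

\begin{proof}
We first introduce auxiliary marks, and then use them to prove the two properties.

{\em Step 1.} Consider a pair $(\xi,\eta)$ as above, whose initial datum is independent of the clocks, and set $\lambda=q_+/p_+<1$. For each $j\in\Z$ we define a system of \emph{$j$-marks}. At time $0$, the excess particles are marked independently, those of level $m$ with probability
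\begin{equation}\label{marks}
\lambda^{m-j}/(1+\lambda^{m-j}).
\end{equation}
If $\lambda=0$, we use the limits of these values. A mark travels and disappears with its particle, with one exception: at an idle ring, if exactly one of the two particles is marked, then the mark is placed on the departure site.

The two particles involved in an idle ring have consecutive levels, the lower one being on the left. So a single mark goes to the lower level with probability $p_+/(p_++q_+)$, and to the upper level otherwise. This is its conditional law under the product measure \eqref{marks}.

Idle rings do not affect $(\xi,\eta)$. Therefore, the joint law of the heights and of the marks is unchanged if the marks on idle bonds are moved by an independent second family of clocks. In that construction, condition on the initial configurations, on the first family, and on the times, but not the directions, of the second family. On a bounded time interval the system splits into finite pieces, and each update preserves the product measure. Thus, after every ring, the marks of the remaining excess particles still have the law \eqref{marks}.

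Set $r(z)=\lceil\sqrt n\,(1+n^{-3}|z|)\rceil$. We sum over $j$, over the sites and over the rings which involve them. Outside an event of probability at most $Cn^3\sum_z\lambda^{r(z)}\le Cn^{-2}$, we obtain, for every $j$ and up to time $n^3T$, that
\begin{equation}\label{good}
\begin{array}{l}
\text{an excess particle of level $m$ at $z$ is $j$-marked if $m\le j-r(z)$,}\\
\text{and it is not $j$-marked if $m\ge j+r(z)$.}
\end{array}
\end{equation}
We assume \eqref{good} for the pairs $(\xi,\eta_k)$, $(\xi,\eta_{k'})$ and $(\eta_k,0)$. We can also assume that $n$ is so large that $r(z)\le\delta n(1+|x|)$ for $t\le T$.

{\em Step 2.} Let $S$ be the set of $j$-marked sites for $(\xi,\eta_k)$, and let $S'$ be the set of $j'$-marked sites for $(\xi,\eta_{k'})$. We claim that, if $S\subset S'$ on a bond just before one of its rings, then the same holds after the ring.

We can suppose that $S$ meets the bond after the ring. In case (a), that site was already in $S$, hence in $S'$. It remains in $S'$ because $\eta_{k'}\le\eta_k$. In case (b), we only have to consider $A$-rings. We have $N_\xi>N_{\eta_k}\ge N_{\eta_{k'}}$, so that neither system loses a mark. After the ring, in either system, a single mark is on the arrival site if $N_\xi=1$, and on the departure site if $N_\xi=2$. Two marks fill the bond. The claim follows.

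Consequently, from every site of $S\setminus S'$ there is a backward path contained in $S\setminus S'$. Let $\xi>\eta_k$ at $(\tau,z)$, and choose
\[
j=(h-g_k)(\tau,z)+r(z),\qquad j'=(h-g_{k'})(\tau,z)-r(z).
\]
By \eqref{good}, this site belongs to $S\setminus S'$. Each point $(\tau',z')$ of the path is an excess particle for both pairs. So \eqref{good} gives $h-g_k\le j+r(z')$ and $h-g_{k'}\ge j'-r(z')$ at that point. These inequalities imply \eqref{two}.

{\em Step 3.} Let $\xi(\tau,z)=1$ and $j=g_k(\tau,z)+r(z)$. Let $\zeta$ be the configuration of the particles of $\eta_k$ which are not $j$-marked for the pair $(\eta_k,0)$. After an $A$-ring, a lone particle of $\zeta$ is on the arrival site. Hence, $\zeta$ is a nonnegative solution. By \eqref{good}, $\zeta(\tau,z)=0$. Thus, $(\tau,z)$ is an excess particle of $(\xi,\zeta)$, and we take its trajectory as the backward path. At a point $(\tau',z')$ of this path where $\eta_k=1$, the particle of $\eta_k$ is marked, so that $g_k\le j+r(z')$. This proves (ii).
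\end{proof}

We come to the estimates announced in the introduction.

\begin{thm}\label{grad}
Fix $T\ge1$. Let $\xi$ have a deterministic initial datum such that $|h^n(0,x)|\le M(1+|x|)$ on $\R$, with $M\ge1$. Set $L=10TM^2$ and let $10L\le k\le n^{1/25}$. With probability at least $1-Cn^{-5/4}$, where $C$ does not depend on $M$, $k$ or the datum, the following estimates hold for $t\le T$:
\begin{gather}
|h^n(t,x)|\le(L-2)(1+|x|),\qquad x\in\R,\label{sup}\\
\eta_{-k}\le\xi\le\eta_k\quad\text{at every site such that}\quad k^2t>24L(1+|x|).\label{dom}
\end{gather}
\end{thm}

\begin{proof}
We apply Propositions \ref{barrier} and \ref{paths} with $\delta=1$. Let $b$ be the barrier with $s=x_0=0$ and $k_2=-k_1=2M$. By \eqref{low}, $h^n\le b^n+M+1$ at time $0$, hence at all times. Then \eqref{up} gives
\[
h^n(t,x)\le 4M+4TM^2+(2M+1)|x|\le8TM^2(1+|x|).
\]
Together with its mirror version, this proves \eqref{sup}.

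Suppose that $\xi>\eta_k$ at $(t,x)$. Let $(0,x+D)$ be the endpoint of the path in Proposition \ref{paths}(i), with $k'=k/2$. From \eqref{plane}, \eqref{two} and \eqref{sup} we obtain
\[
kD-k^2t\ge-Lw,\qquad \frac k2D-\frac{k^2}4t\le Lw .
\]
It follows that $k^2t\le6Lw$ and $k|D|\le5Lw$. Since $k\ge10L$, we have $|D|\le w/2$. As $w\le2(1+|x|)+|D|$, this gives $w\le4(1+|x|)$. Hence, $k^2t\le24L(1+|x|)$. This is the second inequality in \eqref{dom}, and the first one is its mirror version.
\end{proof}

\section{Convergence to problem \eqref{HJ}}\label{sec4}

In this section, $n$ ranges over an infinite subset of $\N$. For each $n$ we are given a solution $\xi_n$ with a deterministic initial datum, and $h^n$ denotes its rescaled height.

\begin{hyp}\label{data}
\begin{enumerate}[\rm (i)]
\item $h^n(0,\cdot)$ converges locally uniformly to a continuous function $f$;
\item there exists $M\ge1$ such that $|h^n(0,x)|\le M(1+|x|)$ for every $n$ and $x$.
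\end{enumerate}
\end{hyp}

\subsection{Convergence of the heights}

We say that $v\in C([0,\infty)\times\R)$ is an \emph{admissible solution} of \eqref{HJ} if it is a viscosity solution (see \cite{CIL}), it is locally Lipschitz continuous for $t>0$ and, for every $T>0$, there exists $C_T$ such that
\begin{equation}\label{class}
|v(t,x)|\le C_T(1+|x|),\qquad |D_xv(t,x)|\le C_T\Big(\frac{1+|x|}{t}\Big)^{1/2}
\end{equation}
almost everywhere in $(0,T]\times\R$.

\begin{lemm}\label{uniq}
Problem \eqref{HJ} has at most one admissible solution.
\end{lemm}

\begin{proof}
Let $v_1,v_2$ be admissible solutions. For $\eps>0$ and $\kappa>12C_T$, set
\[
\psi(t,x)=\eps e^{\kappa\sqrt t}(1+x^2)+\eps(T-t)^{-1}.
\]
If $v_1-v_2-\psi$ is positive somewhere in $[0,T)\times\R$, then it attains its maximum at a point $(t,x)$ with $0<t<T$. The usual doubling of variables near this point provides numbers $a_1,a_2$ such that $a_1-a_2=D_x\psi(t,x)$ and $D_t\psi(t,x)\le H(a_1)-H(a_2)$. These numbers are limits of spatial derivatives of test functions touching $v_1$ and $v_2$, so they satisfy the gradient bound in \eqref{class}. Therefore,
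\[
\frac{\kappa}{2\sqrt t}(1+x^2)\le\frac{4C_T}{\sqrt t}(1+|x|)^{1/2}|x|\le\frac{6C_T}{\sqrt t}(1+x^2),
\]
which is impossible. Letting $\eps$ tend to $0$ gives $v_1\le v_2$, and the roles of $v_1$ and $v_2$ can be exchanged.
\end{proof}

\begin{thm}\label{conv}
Under Hypotheses $\ref{data}$, problem \eqref{HJ} has a unique admissible solution $v$. Almost surely, $h^n$ converges to $v$ locally uniformly in $[0,\infty)\times\R$.
\end{thm}

\begin{proof}
By the Borel--Cantelli lemma, almost surely the conclusions of Propositions \ref{barrier}, \ref{paths} and Theorem \ref{grad}, with their mirror versions, hold for every rational choice of the parameters and all sufficiently large $n$. We fix such a realization. In particular, $g_k^n$ converges locally uniformly to $kx+H(k)t$ for every rational $k$. By Lemma \ref{uniq}, it suffices to show that every subsequence of $(h^n)$ has a further subsequence which converges locally uniformly to an admissible solution.

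{\em Step 1: compactness.} Let $s\ge0$, $x_0$ and $k>1$ be rational, and let $\eps>0$. Suppose that, for large $n$,
\begin{equation}\label{mod}
|h^n(s,y)-h^n(s,x_0)|\le\eps+(k-1)|y-x_0|,\qquad y\in\R.
\end{equation}
Consider the barrier with $k_2=-k_1=k$. By \eqref{low} with $\delta$ small, $h^n\le h^n(s,x_0)+2\eps+b^n$ at time $s$, hence at later times. From \eqref{up} and the mirror argument we get
\begin{equation}\label{mod2}
|h^n(t,x)-h^n(s,x_0)|\le2\eps+k|x-x_0|+k^2(t-s)+o(1),
\end{equation}
locally uniformly in $[s,\infty)\times\R$.

For $s=0$, Hypotheses \ref{data} give \eqref{mod}, with $k$ depending only on $\eps$ and on a bound for $|x_0|$. When $(s,x_0)$ varies in a compact subset of $(0,\infty)\times\R$, estimates \eqref{plane}, \eqref{sup} and \eqref{dom} give \eqref{mod}, with a single $k$ for all $\eps$. By \eqref{mod2}, every point has neighbourhoods on which the oscillation of $h^n$ is eventually as small as we wish. A diagonal argument yields a subsequence which converges locally uniformly to a continuous function $v$, with $v(0,\cdot)=f$. By \eqref{mod2}, $v$ is locally Lipschitz continuous for $t>0$. Estimates \eqref{class} follow from \eqref{plane}, \eqref{sup} and \eqref{dom}.

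{\em Step 2: comparison with cones.} Let $k_1<k_2$, $0<s<t_0$, $R>0$ and $c,x_0\in\R$. Suppose that
\begin{equation}\label{bdry}
v(t,x)\le c+\Lambda(x-x_0)+H(k_1)(t-s)
\end{equation}
on the bottom and on the lateral sides of $[s,t_0]\times[x_0-R,x_0+R]$. We claim that
\begin{equation}\label{cone}
v(t_0,x_0)\le c+H(k_2)(t_0-s).
\end{equation}
By slightly increasing $c$ and using continuity, we can assume that \eqref{bdry} is strict and that the parameters are rational. Then \eqref{low} gives $h^n\le c+b^n$, for large $n$, on the bottom and in a fixed neighbourhood of the lateral sides for $s\le t\le t_0$. By Proposition \ref{comp}(ii), no ring can produce a first violation of this inequality inside the rectangle. Now \eqref{up} yields \eqref{cone}.

{\em Step 3: the equation.} Let $\psi$ be smooth and let $v-\psi$ have a local maximum at $(t_0,x_0)$, with $t_0>0$. Denote by $a$ and $\omega$ the values of $D_x\psi$ and $D_t\psi$ at this point. Fix $\eps>0$ and set $k_1=a-\eps$, $k_2=a+\eps$. For small $\ell>0$, take
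\[
s=t_0-\ell,\qquad R=\eps^{-1}(1+|\omega-H(k_1)|)\ell,\qquad c=v(t_0,x_0)-\omega\ell+\eps\ell .
\]
On the rectangle of Step 2 we have $v\le c+a(x-x_0)+\omega(t-s)$, if $\ell$ is small enough. Since $\Lambda(x)=ax+\eps|x|$, condition \eqref{bdry} is satisfied. Then \eqref{cone} gives $\omega\le H(a+\eps)+\eps$. Hence, $\omega\le H(a)$ and $v$ is a subsolution. By the mirror argument, $-v$ is a subsolution too. As $H$ is odd, $v$ is a supersolution.
\end{proof}

\subsection{Segregation of the species}

Let $\mu_n^\pm(t)$ be the measures on $\R$ which give mass $n^{-1}\xi_n^\pm(n^3t,z)$ to the point $n^{-2}(z-n^3t)$, for every $z\in\Z$. Their difference is the distributional derivative of $h^n(t,\cdot)$. We say that $t>0$ is a \emph{regular time} if $v$ is differentiable at $(t,x)$, as a function of both variables, for almost every $x$. By Rademacher's theorem, almost every time is regular.

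\begin{thm}\label{seg}
Under Hypotheses $\ref{data}$, the following properties hold almost surely.
\begin{enumerate}[\rm (i)]
\item Let $v$ be differentiable at $(t_0,x_0)$, with $t_0>0$. If $D_xv(t_0,x_0)<0$ (resp. $D_xv(t_0,x_0)>0$), then some neighbourhood of $(t_0,x_0)$ contains no $A$ (resp. no $B$) of $\xi_n$, for all large $n$.
\item For every regular time $t$, the measures $\mu_n^\pm(t)$ converge vaguely to $(D_xv(t,x))^\pm dx$.
\end{enumerate}
\end{thm}

\begin{proof}
We keep the realization fixed in the previous proof. Let $v$ be differentiable at $(t_0,x_0)$ and set $a=D_xv(t_0,x_0)$. A viscosity solution satisfies the equation at its points of differentiability. Hence,
\begin{equation}\label{taylor}
v(t_0-\theta,x_0+D)-v(t_0,x_0)=aD-H(a)\theta+o(|\theta|+|D|).
\end{equation}

{\em Step 1.} Let $k>\max\{a,-a/2\}$ be rational. We prove that $\xi_n\le\eta_k$ in some neighbourhood of $(t_0,x_0)$, for all large $n$.

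Otherwise, along a subsequence, there are sites with $\xi_n>\eta_k$ whose rescaled coordinates tend to $(t_0,x_0)$. Choose a rational $k'$ with $\max\{a,-a/2\}<k'<k$, and a small $\ell>0$. We follow the paths of Proposition \ref{paths}(i) backward until $s=t_0-\ell$ or $|y-x_0|\ge\ell$. Up to a subsequence, the stopping points converge to $(t_0-\theta,x_0+D)$, where
\begin{equation}\label{exit}
\theta\ge0,\qquad\max\{\theta,|D|\}=\ell .
\end{equation}
We let $\delta$ tend to $0$ along the subsequence. From \eqref{two} and \eqref{taylor} we get
\[
k'D-(k')^2\theta\le aD-H(a)\theta+o(\ell)\le kD-k^2\theta .
\]
Set $\chi(u)=(u^2-H(a))/(u-a)$. The previous inequalities become
\[
\chi(k)\theta-o(\ell)\le D\le\chi(k')\theta+o(\ell).
\]
If $a\ge0$, then $\chi(u)=u+a$. If $a<0$, then $\chi'(u)$ has the sign of $u^2+2|a|u-a^2$, which is positive for $u\ge|a|/2$. In both cases $\chi(k')<\chi(k)$. Hence, $\theta$ and $D$ are $o(\ell)$, which contradicts \eqref{exit} for small $\ell$.

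{\em Step 2.} To prove (i), by symmetry we can assume that $a<0$. Fix a rational $k\in(|a|/2,|a|)$. Suppose that, along a subsequence, there are sites with $\xi_n=1$ whose rescaled coordinates tend to $(t_0,x_0)$. We stop the paths of Proposition \ref{paths}(ii) as in Step 1, and obtain $(\theta,D)$ satisfying \eqref{exit}. If $\ell$ is small, then $\eta_k=1$ at the stopping points, by Step 1. Therefore, $D\le k\theta$.

Since $a<0$ and $h^n$ converges to $v$, the nearest $B$ to the left of the chosen site also tends to $(t_0,x_0)$. Along its past trajectory, $h^n$ equals a constant which tends to $v(t_0,x_0)$. Fix $\eps>0$. By \eqref{taylor}, for small $\ell$ we have $v>v(t_0,x_0)$ on the segment
\[
\{(t_0-u,\,x_0+|a|u-\eps\ell):\ |u|\le2\ell\}.
\]
So, for large $n$, the trajectory of this $B$ stays to the right of the segment. The backward path consists of sites holding an $A$, and no ring exchanges an $A$ with a $B$. Hence, the path stays to the right of that trajectory, and $D\ge|a|\theta-\eps\ell$. Together with $D\le k\theta$ and $k<|a|$, this contradicts \eqref{exit} when $\eps$ is small.

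{\em Step 3.} Let $t$ be regular. By \eqref{plane} and \eqref{dom}, the sequences $(\mu_n^\pm(t))$ are vaguely relatively compact, and their limit points have locally bounded densities $u_\pm\ge0$. Along a common convergent subsequence, Theorem \ref{conv} gives $u_+-u_-=D_xv(t,\cdot)$. By Step 1, for every rational $k>0$ we have $u_+\le k$ almost everywhere on $\{0\le D_xv(t,\cdot)<k\}$. So $u_+\le D_xv(t,\cdot)$, and therefore $u_-=0$, almost everywhere on $\{D_xv(t,\cdot)\ge0\}$. By the mirror argument, $u_+=0$ almost everywhere on $\{D_xv(t,\cdot)\le0\}$. This proves (ii).
\end{proof}

\section{Asymptotic behaviour of the density}\label{sec5}

Fix $\varrho_0\in(0,1/2]$. We now assume that the variables $\xi(0,z)$ are independent of each other, of the clocks and of $(U_z)$, and that $\PP(\xi(0,z)=1)=\PP(\xi(0,z)=-1)=\varrho_0$. By translation invariance, the mean of $\xi(\tau,0)$ is conserved, so that we can set
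\[
\varrho(\tau)=\PP(\xi(\tau,0)=1)=\PP(\xi(\tau,0)=-1).
\]
Let $W$ be a standard two-sided Brownian motion and let $\sigma=\sqrt{2\varrho_0}$.

\begin{thm}\label{main}
Let Hypotheses $\ref{hyp}$ be satisfied. Almost surely, problem \eqref{HJ} with $f=W$ has a unique admissible solution $V$. Moreover, the following properties hold.
\begin{enumerate}[\rm (i)]
\item Let $\gamma=1$ and $v(t,x)=\sigma V(\sigma t,x)$. For every $t>0$, the triple $(h^n,\mu_n^+(t),\mu_n^-(t))$ converges in law to
\[
\big(v,\ (D_xv(t,x))^+dx,\ (D_xv(t,x))^-dx\big),
\]
with respect to locally uniform and vague convergence.
\item The constant $c_*=\E\int_0^1(D_xV(1,x))^+dx$ belongs to $(0,\infty)$, and
\[
\lim_{\tau\to\infty}\tau^{1/3}\varrho(\tau)=c_*\,(2\varrho_0/\gamma)^{1/3}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $M_n$ be the maximum of $1$ and $\sup_x|h^n(0,x)|/(1+|x|)$. The maximal form of Hoeffding's inequality, applied on the sets $\{2^{i-1}\le1+|x|<2^i\}$, gives
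\begin{equation}\label{tail}
\PP(M_n>u)\le\sum_{i\ge1}4\exp(-2^{i-3}u^2)\le Ce^{-u^2/4},\qquad u\ge1 .
\end{equation}
By Donsker's theorem, $h^n(0,\cdot)$ converges in law to $\sigma W$. By \eqref{tail} and Skorokhod's representation theorem, every subsequence has a further subsequence along which the initial data can be realized so that Hypotheses \ref{data} hold almost surely, with $f=\sigma W$. We take the clocks independent of these data and apply Theorems \ref{conv} and \ref{seg}.

In particular, the admissible solution $v$ exists almost surely, and $V(t,x)=\sigma^{-1}v(t/\sigma,x)$ is the admissible solution with datum $W$. The solution map has a Borel graph, so that $V$ is a measurable function of $W$. By uniqueness and the invariances of $W$, the fields
\begin{equation}\label{sym}
-V(t,x),\qquad V(t,x+y)-W(y),\qquad u^{-1}V(u^3t,u^2x)
\end{equation}
have the same law as $V$, for every $y\in\R$ and $u>0$. Hence, the probability that a given time is regular does not depend on that time. By Fubini's theorem, it equals one. Property (i) follows.

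(ii) Let $Z_n$ be the mass which $\mu_n^+(1)$ gives to $(0,1]$. Then $0\le Z_n\le n$ and $\E Z_n=n\varrho(n^3)$. By (i), $Z_n$ converges in law to $\int_0^1(D_xv(1,x))^+dx$.

We condition on the initial datum and apply Theorem \ref{grad} and \eqref{plane}, with $T=\delta=1$, $M=M_n$ and $k=100M_n^2$. By \eqref{tail}, the condition $k\le n^{1/25}$ fails with probability at most $Cn^{-2}$. Since $k^2>48L$, estimate \eqref{dom} applies on $\{1\}\times[0,1]$, and it gives $Z_n\le g_k^n(1,1)-g_k^n(1,0)\le k+3$. Therefore,
\[
Z_n\le103M_n^2+n1_{E_n},\qquad\text{where}\quad\PP(E_n)\le Cn^{-5/4}.
\]
Together with \eqref{tail}, this shows that $(Z_n)$ is uniformly integrable. Using \eqref{sym}, we conclude that $c_*<\infty$ and
\[
\lim_{n\to\infty}n\varrho(n^3)=\sigma\,\E\int_0^1(D_xV(\sigma,x))^+dx=\sigma^{2/3}c_* .
\]
The exclusion process preserves the density of a translation invariant law. So $\varrho$ is nonincreasing, by Proposition \ref{comp}(i), and the limit holds along all real times. The factor $\gamma^{-1/3}$ comes from the change of the time unit.

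Finally, suppose that $c_*=0$. The first two invariances in \eqref{sym} show that $V(1,\cdot)$ is almost surely constant. Then
\[
W(y)=V(1,0)-\big(V(1,y)-W(y)\big)
\]
is the difference of two variables distributed as $V(1,0)$. This is impossible, since the laws of $W(y)$, $y>0$, are not tight. Hence, $c_*>0$.
\end{proof}

\begin{rmk}
Theorem \ref{main} characterizes $c_*$ but does not evaluate it in closed form. Our arguments use the height function and the equality of the two drifts. They do not cover higher dimensions or unequal drifts.
\end{rmk}

\section{Examples}\label{sec6}

The first example concerns Theorem \ref{main}. The second one shows how the nonconvexity of $H$ appears at an interface between the species.

\begin{example}
Let $p_\pm=1$ and $q_\pm=0$, so that all the particles jump only to the right. If every site initially holds an $A$ or a $B$, independently and with equal probabilities, then $\varrho(\tau)\sim c_*\tau^{-1/3}$. The same formula, with the same constant, holds for $p_\pm=1+d_\pm$ and $q_\pm=d_\pm$, for arbitrary $d_+,d_-\ge0$.
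\end{example}

\begin{example}
Let $a_1,a_2>0$ and let Hypotheses \ref{data} hold with $f(x)=\max\{-a_1x,a_2x\}$. This describes $B$'s of density $a_1/n$ behind $A$'s of density $a_2/n$. Since $f$ is convex and Lipschitz continuous, Hopf's formula \cite{BE} gives
\[
v(t,x)=\max_{-a_1\le k\le a_2}\big(kx+k|k|t\big).
\]
The tangent from $(a_2,a_2^2)$ to the concave part of the graph of $H$ touches it at $k=-(\sqrt2-1)a_2$. By Theorem \ref{seg}, the limiting rescaled density of the $B$'s immediately behind the interface is $\min\{a_1,(\sqrt2-1)a_2\}$.
\end{example}

\appendix
\section{}

We prove the estimate for the stationary current used in Proposition \ref{barrier}. We rely on the Kipnis--Varadhan inequality \cite{KV}, in its nonreversible and time-dependent form (see \cite{CLO,GJ}). Let $\eta$ be a stationary nearest-neighbour exclusion process with Bernoulli law $\nu$, and let $\eta^{y,y+1}$ be obtained from $\eta$ by exchanging the values at $y$ and $y+1$. Suppose that the local functions $F_\tau$ satisfy
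\[
\Big(\int F_\tau u\,d\nu\Big)^2\le N_\tau\sum_y\int\big(u(\eta^{y,y+1})-u(\eta)\big)^2d\nu
\]
for every local function $u$. Then
\begin{equation}\label{KVin}
\E\sup_{\tau_1\le\tau_2}\Big(\int_0^{\tau_1}F_\tau(\eta(\tau,\cdot))d\tau\Big)^2\le C\int_0^{\tau_2}N_\tau\,d\tau,
\end{equation}
where $C$ depends only on the total jump rate.

\begin{prop}\label{BG}
Fix $T\ge1$, $\delta>0$ and $\phi$ as in Section $\ref{sec2}$. If $1\le K\le n$ and $|k|\le K$, then
\[
\PP\Big(\sup_{t\le T}|I_{\eta_k}(0,t)-H(k)t|>\delta\Big)\le CK^6n^{-3/2}.
\]
\end{prop}

\begin{proof}
By symmetry we can assume that $k>0$. Set $\eta=\eta_k$, $\rho=k/n$ and $\bar\eta=\eta-\rho$. Then
\[
\beta_\eta(z)=\rho^2+\rho\big(\bar\eta(z)+\bar\eta(z+1)\big)+\bar\eta(z)\bar\eta(z+1).
\]
Since $\sum_z\phi_\tau(z)=n^2$, the first term contributes exactly $k^2t$. By independence at a fixed time and Jensen's inequality, the supremum of the contribution of the second term has fourth moment at most $C\rho^4(n^2\rho+n^4\rho^2)\le CK^6n^{-2}$.

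For the third term, we set $\ell=\lceil n^{3/2}\rceil$ and write $\sum_z\phi_\tau(z)\bar\eta(z)\bar\eta(z+1)=F_\tau+F'_\tau$, where
\begin{gather*}
F'_\tau=\frac1\ell\sum_z\sum_{i=1}^{\ell}\phi_\tau(z)\bar\eta(z)\bar\eta(z+i),\qquad
F_\tau=\sum_y\big(\eta(y)-\eta(y+1)\big)Y_y,\\
Y_y=\sum_{i=1}^{\ell-1}\frac{\ell-i}{\ell}\phi_\tau(y-i)\bar\eta(y-i).
\end{gather*}
The summands of $F'_\tau$ are orthogonal in $L^2(\nu)$, and $\sum_z\phi_\tau(z)^2\le Cn^2$. Hence, $\int(F'_\tau)^2d\nu\le Ck^2/\ell$. Since $Y_y$ does not depend on $\eta(y)$ and $\eta(y+1)$, we have
\[
\int F_\tau u\,d\nu=\frac12\sum_y\int\big(\eta(y)-\eta(y+1)\big)Y_y\big(u(\eta)-u(\eta^{y,y+1})\big)d\nu .
\]
By the Cauchy--Schwarz inequality, \eqref{KVin} applies with $N_\tau=\rho\sum_y\int Y_y^2d\nu\le Ck^2\ell$. So the supremum of the contribution of the third term has second moment at most
\[
Cn^{-6}\big(n^3k^2\ell+n^6k^2\ell^{-1}\big)\le Ck^2n^{-3/2}.
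\]
The assertion follows from Markov's inequality.
\end{proof}

\end{document}
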